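\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic double exponential growth]{Double exponential growth is generic for the Euler equation near a rear stagnation point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vorticity gradient of a two dimensional Euler flow grows at most double exponentially, and specially designed solutions are known to attain this rate. We show that near a rear stagnation point no design is needed. Perturb the stagnation flow in a half plane by any small, smooth, compactly supported vorticity. If this vorticity is not identically zero on the boundary, its gradient grows double exponentially. Otherwise its gradient on the boundary decays exponentially. The same alternative holds for the flow past an arbitrary smooth obstacle, if the vorticity avoids the incoming dividing streamline. No assumption is made on symmetry, sign or shape. The proof rests on a monotonicity formula for the strain along boundary trajectories.
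\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

We consider the Euler equation in an unbounded planar domain $D$,
\begin{equation}\label{euler}
\omega_t+(u\cdot\nabla)\omega=0,\qquad \omega(\cdot,0)=\omega_0,
\end{equation}
\begin{equation}\label{BSL}
u=Au^*+K_D[\omega].
\end{equation}
Here $u^*$ is a steady irrotational stream tangent to $\partial D$, and $A>0$ is its strength. The Biot--Savart velocity $K_D[\omega]$ is the divergence free field with curl $\omega$ which is tangent to $\partial D$ and decays at infinity. We write $\nabla^\perp=(\partial_2,-\partial_1)$.

\begin{definition}\label{settings}
We study two settings.
\begin{itemize}
\item[(H)] \emph{Stagnation flow.} $D=\{x_2>0\}$ and $u^*=(-x_1,x_2)$. We put $\Gamma=\emptyset$.
\item[(E)] \emph{Flow past an obstacle.} $D$ is the exterior of a smooth Jordan curve, $u^*\to(1,0)$ at infinity, and $u^*$ and $K_D[\omega]$ have no circulation around $\partial D$. The field $u^*$ vanishes at a front point and at a rear point of $\partial D$. We let $\Gamma$ be the streamline from infinity to the front point, together with that point.
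\end{itemize}
\end{definition}

In both settings smooth compactly supported data give unique global smooth solutions (see \cite{MB}, and \cite{Kikuchi} for exterior domains).

The arguments of Wolibner \cite{Wolibner} and H\"older \cite{Holder} bound the vorticity gradient by a double exponential in time. Kiselev and \v Sver\'ak \cite{KS} proved that this rate is attained at the boundary of a disk. Their solution develops a version of the Bahouri--Chemin singularity \cite{BC} at a stagnation point. The construction was extended to symmetric domains by Xu \cite{Xu}, and to the curvature of patches by Li \cite{Li} and Kiselev and Li \cite{KL}. Zlato\v s \cite{Zlatos} obtained the maximal rate in the half plane. These examples are odd with respect to an axis, and they start from a steep transition between two large regions of opposite vorticity. Chen and Zhang \cite{CZ} recently assembled an example in the whole plane, with unbounded velocity, from infinitely many designed pieces.

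Much less is known about typical solutions. Yudovich conjectured that unbounded growth occurs for a substantial set of flows, and used the boundary to exhibit large classes of such flows \cite{Yudovich,MSY}. Alazard and Said \cite{AS} proved that unbounded growth is generic on the torus and in the plane, without a rate. Linear growth near stable steady states is studied by Drivas, Elgindi and Jeong \cite{DEJ}, and Jeong, Yao and Zhou \cite{JYZ} proved superlinear growth for an open set of data on the torus. This leaves a wide gap between the rate that is possible and the rates known to be typical.

We close this gap near the streams of Definition \ref{settings}, by determining exactly which data have double exponential growth on the boundary. The main results are the following.

\begin{thm}\label{main}
In setting \textup{(H)} or \textup{(E)}, let $\mathcal C\subset\overline D\setminus\Gamma$ be compact. There is $\varepsilon=\varepsilon(D,\mathcal C)>0$ such that the following holds for every $A>0$ and every $\omega_0\in C^\infty(\overline D)$ supported in $\mathcal C$ with $\norm{\omega_0}_{C^4}\le\varepsilon A$.
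\begin{itemize}
\item[(i)] If $\omega_0$ is not identically zero on $\partial D$, there is $c>0$ such that
\[
\norm{\nabla\omega(\cdot,t)}_{L^\infty(\partial D)}\ge\exp(e^{ct})\qquad\text{for all large }t.
\]
\item[(ii)] If $\omega_0=0$ on $\partial D$, then $\norm{\nabla\omega(\cdot,t)}_{L^\infty(\partial D)}$ tends to zero exponentially.
\end{itemize}
\end{thm}

\textbf{Remark}. If $\mathcal C$ contains a neighborhood in $\overline D$ of a boundary point, the data in (ii) lie in a closed subspace of infinite codimension. So double exponential growth holds on an open and dense subset of a full neighborhood of zero, in the $C^\infty$ topology of data supported in $\mathcal C$. Equivalently, any fixed smooth vorticity with compact support off $\Gamma$ and nonzero trace has this growth in every sufficiently fast stream.

\medskip
Part (i) follows from a description of what happens to the whole trace. Above any level, it collapses onto finitely many moving points.

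\begin{thm}\label{collapse}
Under the assumptions of Theorem \ref{main}, for each $\lambda>0$ there are $n$ and $c>0$ such that, for all large $t$, the set $\{x\in\partial D:|\omega(x,t)|\ge\lambda\}$ is covered by $n$ arcs of length $\exp(-e^{ct})$.
\end{thm}

\textbf{Remark}. The results are perturbative, and they use the fact that fluid leaving the rear point never returns. We do not treat bounded domains, or vorticity that meets $\Gamma$.

\medskip
Let us describe the proof. The stream squeezes the vorticity into tall columns over the wall. Formally, the trace $g$ then obeys
\begin{equation}\label{model}
g_t+vg_x=0,\qquad -v_x=A+Hg,
\end{equation}
where $H$ is the Hilbert transform. With $A=0$, this is the constant density case of the model of Luo and Hou \cite{LH}. Do, Hoang, Radosz and Xu \cite{DHRX} constructed a solution of it with double exponential growth. We show that for \emph{every} solution of \eqref{model} the strain $Hg$ increases along \emph{every} trajectory, its derivative being a Dirichlet integral (Lemma \ref{identity}). A related sign inequality for odd functions of one sign on a half period is the key step in \cite{CHKLSY}; see also \cite{Chen}. The monotonicity forces each particle with nonzero vorticity into a steep front. From then on the front sharpens itself by the feedback found in \cite{KS}.

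The main difficulty is to justify \eqref{model} for all time, for traces that may be arbitrarily small or oscillatory. The columns lean at an angle proportional to the surrounding vorticity, and this destroys the monotonicity. We prove by induction in time that all vorticity above the level $t^{-9/10}$ has already collapsed. The angle therefore decays, and it does so fast enough to recover the monotonicity.

In Section 2 we state a local form of the theorems and reduce it to two propositions. Section 3 describes the columns. The two propositions are proved in Sections 4 and 5. In Section 6 we deduce Theorems \ref{main} and \ref{collapse}.

\section{The local problem}

In Sections 2--5 we write $z=x+iy$, and set
\[
\Hp=\{y>0\},\qquad \Sigma=\R\times[0,1],\qquad I=[-2,2].
\]
The real axis is the \emph{wall}. For $c\in\R$, $B(c,r)$ is the half disk $\{z\in\Hp:|z-c|<r\}$. Double integrals are taken with respect to area. The operator $K=K_\Hp$ is given by
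\begin{equation}\label{K}
(K_1-iK_2)[\omega](z)=\frac1{2\pi i}\iint_\Hp\Big(\frac1{z-\zeta}-\frac1{z-\bar\zeta}\Big)\omega(\zeta).
\end{equation}
For a field $u$ tangent to the wall, let $v(x,t)=u_1(x,0,t)$, and let $X(\xi,t)$ be the flow of $v$, with $X(\xi,0)=\xi$. We call $\xi$ a \emph{label}. The central property is that the wall is compressed everywhere:
\begin{equation}\label{boot}
-v_x\ge A/2\qquad\text{on }\R\times[0,T].
\end{equation}

\begin{definition}\label{local}
A \emph{local flow} with constants $A,C_0$ consists of a smooth function $\omega$ on $\overline\Hp\times[0,\infty)$ and a smooth field $u$ on $\Sigma\times[0,\infty)$ with these properties.
\begin{itemize}
\item[(L1)] $\omega_t+u\cdot\nabla\omega=0$ in $\Sigma$. Also $|\omega|\le1$, $\norm{\omega(\cdot,0)}_{C^4}\le1$, and $\omega(\cdot,t)$ is supported in $I\times[0,2]$.
\item[(L2)] $u$ is tangent to the wall, and $\operatorname{div}(u/\kappa)=0$ for a smooth function $\kappa(z)\in[\frac12,2]$.
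\item[(L3)] $u=K[\omega]+b$, where $|\nabla b-A\operatorname{diag}(-1,1)|\le A/100$ and $\norm{\nabla b}_{\dot C^{1/2}(\Sigma)}\le A$.
\item[(L4)] Whenever \eqref{boot} holds, $|\partial_yb_1(X(0,t),0,t)|\le C_0/t$ for $1\le t\le T$.
\end{itemize}
\end{definition}

Let $g(x,t)=\omega(x,0,t)$ and $f=g(\cdot,0)$. Then $g(X(\xi,t),t)=f(\xi)$.

\begin{thm}\label{localthm}
There is $A_0(C_0)$ such that every local flow with $A\ge A_0$ satisfies \eqref{boot} for all $T$. Moreover, for each $\lambda>0$ there are $n$ and $c>0$ such that $\{|g(\cdot,t)|\ge\lambda\}$ is covered by $n$ intervals of length $\exp(-e^{ct})$ for all large $t$.
\end{thm}

Until Section 6, the constants $C$, and those implicit in $O(\cdot)$ and $\lesssim$, depend only on $C_0$. We choose large constants $T_1$, $T_2\ge T_1^{2000}$ and $A_0\ge(8T_2)^{10}$, in this order. We often omit the time variable.

To measure how steep the trace is around a particle, we define, for $\xi\in\R$ and $0<\delta\le1$,
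\[
\rho_\delta=\min_{\eta\in I,\ |\eta-\xi|\ge\delta}|X(\eta)-X(\xi)|,\qquad
\rho^*=\max_{\eta\in I}|X(\eta)-X(\xi)|,\qquad
R_\delta=\log\frac{\rho^*}{\rho_\delta}.
\]
Thus $R_\delta$ counts the scales around $X(\xi)$ on which $g$ can vary by more than $\delta$.

\begin{definition}
A label $\xi$ is \emph{deep} at time $t\ge1$ if $R_{t^{-4}}(\xi,t)\ge t^{12}$. Otherwise it is \emph{shallow}.
\end{definition}

\begin{prop}\label{deep}
Assume \eqref{boot}, and let $\xi$ be deep at some time $t\in[T_1,T]$. Then $-v_x(X(\xi,T),T)\ge0.9A$. Furthermore, $\xi$ lies in a closed interval $J$ with $|J|\ge t^{-4}$ and
\begin{equation}\label{tiny}
|X(J,\tau)|\le\exp\big(-t^{2+5\tau/t}\big)\qquad\text{for }t\le\tau\le T.
\end{equation}
\end{prop}

\begin{prop}\label{shallow}
Assume \eqref{boot} with $T\ge T_2$, and let $\xi$ be shallow at all times in $[T^{1/2000},T]$. Then $-v_x(X(\xi,T),T)\ge0.9A$ and $|f(\xi)|<(4T)^{-9/10}$.
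\end{prop}

For bounded times we use a rough consequence of \eqref{boot}, proved in Lemma \ref{inner}:
\begin{equation}\label{rough}
-v_x(x,T)\ge0.98A-Ce^{CT}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{localthm}]
By (L1) and (L3), $-v_x\ge0.9A$ when $t=0$ and when $|x|\ge10$. Suppose that \eqref{boot} holds. Then $-v_x(\cdot,T)\ge0.9A$, by \eqref{rough} if $T\le T_2$ and by the two propositions if $T\ge T_2$. By continuity, \eqref{boot} holds for all $T$.

Given $\lambda$, fix $T\ge T_2$ with $(4T)^{-9/10}\le\lambda$. By Proposition \ref{shallow}, each label $\xi$ with $|f(\xi)|\ge\lambda$ is deep at some time in $[T_1,T]$. Apply Proposition \ref{deep} with any final time $\tau\ge T$. The interval $J$ contains one of the at most $7T^4$ points of $T^{-4}\mathbb Z\cap[-3,3]$, and $|X(J,\tau)|\le\exp(-e^{5\tau/T})$. This gives the covering.
\end{proof}

\section{Vorticity columns}

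In this section and the next two, we assume \eqref{boot} and consider times in $[0,T]$. The present section does not use (L4). A wall interval $[x,x']$ shrinks at the rate
\[
S(x,x')=-\frac{v(x')-v(x)}{x'-x}\ge\frac A2,\qquad S(x,x)=-v_x(x).
\]
We also write $S(Y)$ for the rate of an interval $Y$. By \eqref{K},
\begin{equation}\label{S}
S(x,x')=\beta(x,x')+\frac1\pi\iint_\Sigma\omega(\zeta)\,\Im\frac1{(\zeta-x)(\zeta-x')}.
\end{equation}
The term $\beta$ comes from $b$ and from the vorticity above $\Sigma$. It is the average over $[x,x']$ of a function that lies within $A/50$ of $A$ and has $\dot C^{1/2}$ norm at most $2A$. Put
\[
q(c,r)=-\frac1\pi\int_0^\pi(\omega1_\Sigma)(c+re^{i\alpha})\sin2\alpha\,d\alpha .
\]
Then $|q|\le1$ and $\int_1^\infty|q|\,dr/r\le C$. The next lemma is a form of the Key Lemma of \cite{KS}, without symmetry.

\begin{lemma}\label{key}
If $r=|x-x'|>0$ and $|c-x|\le2r$, then
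\[
S(x,x')=\beta(x,x')+\int_r^\infty q(c,s)\frac{ds}s+O(1),\qquad
S(x,x)=\beta(x,x)+\int_0^\infty q(x,s)\frac{ds}s.
\]
For $z\in\Sigma$ we have $K_2[\omega](z)=y\int_y^\infty q(x,s)\,ds/s+O(y)$, and
\begin{equation}\label{a}
\frac{|K_1[\omega](z)-K_1[\omega](x)|}y\lesssim a(z):=\sum_{j\ge1}2^{-j}\Big(\frac1{(2^jy)^2}\iint_{B(x,2^jy)}|\omega|^3\Big)^{1/3}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
The absolute value of the kernel in \eqref{S} has bounded integral over $B(c,10r)$. Outside this set the kernel is $\Im(\zeta-c)^{-2}+O(r|\zeta-c|^{-3})$. This gives the first formula. The second is the principal value formula for $v_x$. Next, by \eqref{K}, the increment of $K_1-iK_2$ from $x$ to $z$ equals
\[
-\frac y{2\pi}\iint_\Hp\Big(\frac1{(z-\zeta)(x-\zeta)}-\frac1{(z-\bar\zeta)(x-\bar\zeta)}\Big)\omega(\zeta).
\]
Outside $B(x,2y)$ the bracket is $2i\Im(\zeta-x)^{-2}+O(y|\zeta-x|^{-3})$, and its main term contributes only to $K_2$. Inside $B(x,2y)$ we use H\"older's inequality.
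\end{proof}

It follows that $|u_2(z)/y-S(x,x+y)|\le A/25$ in $\Sigma$. Hence
\begin{equation}\label{up}
u_2(z)/y\ge0.9\,S(x,x+y)\ge2A/5 .
\end{equation}
So backward trajectories stay in $\Sigma$. We define the \emph{label} $\xi$ of a particle in $\Sigma$ as its initial $x$ coordinate, and its \emph{foot} as $X(\xi,t)$. The vorticity of the particle is zero unless $\xi\in I$. Since its initial height is at most $y$,
\begin{equation}\label{foot}
|\omega(z)-g(X(\xi))|\le y .
\end{equation}
Along a trajectory, the tilt $p=(x-X(\xi))/y$ satisfies
\begin{equation}\label{tilt}
p'=-\Big(S(x,X(\xi))+\frac{u_2(z)}y\Big)p+\frac{u_1(z)-v(x)}y,\qquad p(0)=0.
\end{equation}
The last term is at most $A/100+C$ in absolute value. Therefore
\begin{equation}\label{cone}
|x-X(\xi)|\le y/50 .
\end{equation}
The fluid standing over a short interval fills only a small part of this cone.

\begin{lemma}\label{thin}
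Let $J$ be an interval of labels, $\ell(t)=|X(J,t)|$, and $\ell(t)\le h\le1$. At time $t$, the particles with label in $J$ and height at most $h$ occupy an area at most $Ch^2(1+\log(h/\ell(t)))^{-100}$.
\end{lemma}

\begin{proof}
By \eqref{cone}, we may assume that $n=\log(h/\ell(t))$ is large. Put $h'=hn^{-100}$, and let $t'\le t$ be the first time at which $\ell\le h'$. By (L2), the flow changes areas by a factor at most $4$. If $t'=0$, the area is therefore at most $4hh'$.

Otherwise $\ell(t')=h'$. By \eqref{cone}, it suffices to show that each of the particles has $y(t')\le h'$. Suppose that one has $y(t')>h'$. On $[t',t]$ we then have $h'<y\le h$ and $\sigma:=\log(y/\ell)\ge0$. Lemma \ref{key}, with $c$ the foot, gives $S(X(J))\le S(x,x+y)+A/25+C(1+\sigma)$. So, by \eqref{up},
\[
\sigma'\le(3+C\sigma/A)(\log y)'.
\]
Both $\sigma(t')$ and the increment of $\log y$ are at most $100\log n$. For large $A$, Gronwall's lemma yields $\sigma(t)\le400\,n^{1/2}\log n$. This contradicts $\sigma(t)\ge n-100\log n$.
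\end{proof}

Let $L(t)=|X(I,t)|\le4e^{-At/2}$. Lemma \ref{thin} with $J=I$ gives
\begin{equation}\label{outer}
\int_{L/2}^\infty|q(c,r)|\frac{dr}r\le C\qquad\text{for every }c\in\R.
\end{equation}
Thus $S(x,x')\le2A$ if $|x-x'|\ge L/2$. Since $\rho^*\ge L/2$, we obtain
\begin{equation}\label{L}
L\ge e^{-2At},\qquad(\log\rho^*)'\ge-2A.
\end{equation}
Here and below, derivatives of Lipschitz functions of time are taken almost everywhere.

Now fix a label $\xi$. Put $x=X(\xi)$ and $\osc(r)=\max_{|x'-x|\le r}|g(x')-g(x)|$. Since $|f'|\le1_I$, the variation of $g$ on each side of $x$, within distance $\rho_\delta$, is at most $\delta$. By \eqref{foot} and \eqref{cone},
\begin{equation}\label{osc}
|\omega-g(x)|\le\osc(2r)+r\quad\text{in }B(x,r),\qquad r\le1.
\end{equation}
We show that the scales below $\rho_\delta$ contribute little.

\begin{lemma}\label{inner}
Let $0<\delta'\le\delta\le1/(1+t)$. Then, at time $t$,
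\[
R_{\delta'}-R_\delta\lesssim1+t+\log\frac\delta{\delta'},\qquad
\int_0^{\rho_\delta}\osc(r)\frac{dr}r\lesssim\delta(1+t),\qquad
\int_0^{\rho_\delta}|q(x,r)|\frac{dr}r\lesssim1.
\]
Moreover, \eqref{rough} holds.
\end{lemma}

\begin{proof}
Let $\sigma=R_{\delta'}-R_\delta$. Its derivative is $S(x,x'')-S(x,x')$, where $x',x''\in X(I)$ are at distances $\rho_\delta,\rho_{\delta'}$ from $x$. The oscillation of $\beta(x,\cdot)$ on $X(I)$ is at most $2AL^{1/2}$. So Lemma \ref{key} and \eqref{osc} give
\[
\sigma'(\tau)\lesssim\delta\sigma+1+Ae^{-A\tau/4}.
\]
Since $\sigma(0)\le\log(\delta/\delta')$ and $\delta t\le1$, the first bound follows. Between the radii $\rho_{2^{-j-1}\delta}$ and $\rho_{2^{-j}\delta}$ we have $\osc\le2^{-j}\delta$, and the logarithm of their ratio is $O(1+t)$. Summing over $j\ge0$ gives the second bound. The third follows from it and \eqref{osc}.

The same computation with $|q|\le1$ gives $R_\delta'\lesssim R_\delta+1+Ae^{-A\tau/4}$, and $R_\delta(0)\le\log(1+4/\delta)$. For $\delta=1/(1+T)$ we get $R_\delta(T)\le Ce^{CT}$. With \eqref{outer} and the third bound, this proves \eqref{rough}.
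\end{proof}

\section{Deep particles}

A \emph{$\delta$-front}, where $\delta\le1$, is a compact interval $J$ of labels together with adjacent intervals $J_-$ on its left and $J_+$ on its right, one of which may be unbounded. We require that $\min|J_\pm|\le\delta\le|J|$, and that $f$ oscillate by at most $\delta$ on each of $J_\pm$. We put
\[
m=f(\min J)-f(\max J),\qquad\ell=|X(J)|,\qquad\ell^*=\min|X(J_\pm)|,\qquad k=\log\frac{\ell^*}\ell .
\]
Note that $k(0)\le0$ and $\ell^*(\tau)\le e^{-A\tau/2}$.

\begin{lemma}\label{front}
At any time $\tau$ with $k\ge0$, and for any $c\in X(J)$,
\begin{equation}\label{qfront}
\Big|q(c,r)-\frac m\pi\Big|\le\frac{|m|}{500}+C\delta+\mu(r)\quad\text{for }\ell\le r\le\ell^*,
\end{equation}
where $\mu\ge0$ and $\int_\ell^{\ell^*}\mu\,dr/r\le C$. Consequently,
\begin{equation}\label{kfront}
\Big|k'-\frac m\pi k\Big|\le\Big(\frac{|m|}{500}+C\delta\Big)k+C+CAe^{-A\tau/4}.
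\end{equation}
\end{lemma}

We first deduce Proposition \ref{deep} from this lemma.

\begin{proof}[Proof of Proposition \ref{deep}]
We begin with a construction that applies to any label $\xi$ at any time $t\ge T_1$. Let $\delta=t^{-4}$. Mark $O(t^4)$ labels in $I$, with spacing at most $\delta$, including $\pm2$ and those of $\xi\pm\delta$ that lie in $I$. Their distances from $x=X(\xi,t)$ at time $t$ include $\rho_\delta$ and $\rho^*$. These distances cut $[\rho_\delta,\rho^*]$ into $O(t^4)$ intervals, which we call gaps.

Consider a gap $(r,r')$ with $r'\ge4r$. Let $J$ be the smallest interval containing $\xi$ and all marked labels at distance at most $r$. Let $J_\pm$ extend from $J$ to the next marked labels, or to infinity if there are none. This is a $\delta$-front, with $\ell(t)\le2r$ and $\ell^*(t)\ge3r'/4$. So $k(t)\ge\log(r'/r)-1$. Integrating \eqref{kfront} from time $0$, we find
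\begin{equation}\label{two}
k(t)\le Ct\quad\text{if }m\le1/t,\qquad k(t)\le Ct\,e^{0.33mt}\quad\text{if }m>1/t.
\end{equation}
In the first case the gap has logarithmic length $O(t)$. In the second case \eqref{qfront} gives $q(x,\cdot)\ge-\mu$ on $[2r,3r'/4]$. We add up the gaps, and use \eqref{outer} and Lemma \ref{inner} for the other scales. This bounds the negative part of $q$:
\begin{equation}\label{negative}
\int_0^\infty q_-(x,r)\frac{dr}r\le Ct^5\qquad\text{for all }x\in\R,\ t\ge T_1.
\end{equation}

Now let $\xi$ be deep at time $t$. Some gap has logarithmic length at least $t^8/C$, so its front has $k(t)\ge t^7$. By \eqref{two}, $mt\ge17\log t$. By \eqref{kfront}, $k'\ge0.3\,mk$ from time $t$ on. Hence
\[
k(\tau)\ge t^7e^{0.3m(\tau-t)}\ge t^{2+5\tau/t}\ge\tau^7\qquad\text{for }t\le\tau\le T.
\]
Since $\ell^*\le1$, this proves \eqref{tiny}. At time $T$, \eqref{qfront} with $c=X(\xi,T)$ gives
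\[
\int_0^\infty q_+(c,r)\frac{dr}r\ge0.3\,mk(T)\ge0.3\,T^6.
\]
This exceeds the bound \eqref{negative} at time $T$. So $S(c,c)\ge\beta(c,c)\ge0.9A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{front}]
For $r>\ell^*/2$ we take $\mu$ to be a constant. Let $\ell\le r\le\ell^*/2$, and consider the particle at $c+re^{i\alpha}$. By \eqref{cone}, its label is in $J_-\cup J\cup J_+$. Suppose that the label is not in $J$. By \eqref{foot}, the vorticity is then within $\delta+r$ of $f(\min J)$ or $f(\max J)$, according as the label is in $J_-$ or $J_+$. If $|\cos\alpha|>1/50$, the foot lies on the same side of $c$ as the particle. The integral of $|\sin2\alpha|$ over the remaining angles is less than $1/1000$. This proves \eqref{qfront}, with $\mu(r)$ a constant times the sum of $r$ and the angular measure of the particles labelled by $J$. Lemma \ref{thin} bounds $\int\mu\,dr/r$.

Finally, $k'=S(X(J))-S(X(J_\pm))$ for one of the signs. So \eqref{kfront} follows from Lemma \ref{key}, \eqref{qfront} and the H\"older bound on $\beta$.
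\end{proof}

\section{Shallow particles}

Fix a label $\xi$ and put $x=X(\xi)$. We introduce two holomorphic functions on $\Hp$,
\[
F(z)=\frac1\pi\int_\R\frac{g(s)}{z-s}\,ds,\qquad N(z)=\frac1{z-x}\int_x^zF(\zeta)\,d\zeta .
\]
Both are smooth up to the wall, where $F=Hg-ig$. Set
\[
V=Hg(x)=\frac1\pi\int_I\log|X(\xi)-X(\eta)|\,f'(\eta)\,d\eta,\qquad Q=\frac1\pi\iint_\Hp|N'|^2 .
\]
If $\omega1_\Sigma$ is replaced in \eqref{S} by the columnar function $g(\Re\zeta)$ on $\Hp$, integration in $\Im\zeta$ gives the average of $Hg$ over $[x,x']$. This average is $\Re N(x')$. So, with $W(\zeta)=(\omega1_\Sigma)(\zeta)-g(\Re\zeta)$,
\begin{equation}\label{split}
S(x,x')=\beta(x,x')+\Re N(x')+E(x'),\qquad E(x')=\frac1\pi\iint_\Hp W\,\Im\frac1{(\zeta-x)(\zeta-x')}.
\end{equation}
We define $E(x)$ by continuity. Differentiating $V$ in time gives
\begin{equation}\label{Vdot}
V'=-\frac1\pi\int_\R S(x,x')\,dg(x').
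\end{equation}

We need three lemmas. The first is the monotonicity formula.

\begin{lemma}\label{identity}
For every real $g\in C_c^\infty(\R)$ and every $x\in\R$,
\[
-\frac1\pi\int_\R\Re N\,dg=Q.
\]
\end{lemma}

\begin{lemma}\label{dirichlet}
Let $T\ge T_2$ and $\delta=T^{-4}$. At all times in $[0,T]$,
\begin{gather*}
|F(x)|\le\big(Q\,(R_\delta+8\log T)\big)^{1/2}+CT^{-3},\\
|N(x\pm\rho_\delta)-F(x)|+|N(x\pm\rho^*)|\lesssim Q^{1/2}\log T+T^{-3}.
\end{gather*}
\end{lemma}

The third lemma bounds $E$. At late times it requires that most of the trace has already collapsed, in the following sense:
\begin{equation}\label{frozen}
\{|g(\cdot,\tau)|\ge\tau^{-9/10}\}\text{ is covered by at most $7\tau^4$ intervals of length $2\exp(-\tau^{20})$.}
\end{equation}

\begin{lemma}\label{error}
Let $\xi$ be shallow at time $t\ge T_1$. If $t>A^{1/10}$, assume \eqref{frozen} for all $\tau\in[t/2,t]$. Then, at time $t$,
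\[
\sup|E|\lesssim t^{-3/2}(1+R_{t^{-4}}),\qquad\Big|\int_\R E\,dg\Big|\lesssim t^{-11/5}(1+R_{t^{-4}}).
\]
\end{lemma}

We prove Proposition \ref{shallow} from these lemmas, and then prove the lemmas.

\begin{proof}[Proof of Proposition \ref{shallow}]
\emph{Step 1: induction in time.} Suppose that the proposition holds with final time $\tau/4\ge T_2$, where $\tau\le T$. Then each label with $|f|\ge\tau^{-9/10}$ is deep at some time $t\in[T_1,\tau/4]$. The interval given by Proposition \ref{deep} contains a point of $\tau^{-4}\mathbb Z\cap[-3,3]$, and $t^{2+5\tau/t}\ge\tau^{20}$. So \eqref{frozen} holds at time $\tau$. To apply Lemma \ref{error} on $[T_1,T]$, we thus need the proposition only for final times in $[A^{1/10}/8,T/4]$. By induction on $\lceil\log_4T\rceil$, we may assume that Lemma \ref{error} applies.

\emph{Step 2: differential inequalities.} Put $t_1=T^{1/2000}$, $Z=T^{1/100}$ and $\cR=R_{T^{-4}}+Z$. On $[t_1,T]$ we have $1+R_{t^{-4}}\le\cR$, and the oscillation of $\beta(x,\cdot)$ on $X(I)$ is $O(Ae^{-At/4})=O(t^{-3})$. Insert \eqref{split} into \eqref{Vdot}, and use $\int dg=0$ and Lemmas \ref{identity} and \ref{error}. We get
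\begin{equation}\label{i}
|V'-Q|\le Ct^{-11/5}\cR.
\end{equation}
Since $F(x)=V-if(\xi)$, Lemma \ref{dirichlet} gives
\begin{equation}\label{ii}
\big(V^2+f(\xi)^2\big)^{1/2}\le(Q\cR)^{1/2}+CT^{-3}.
\end{equation}
Also, $\cR'$ is the difference of the values of $S(x,\cdot)$ at two points of $X(I)$, at distances $\rho_{T^{-4}}$ and $\rho^*$ from $x$. So Lemmas \ref{dirichlet} and \ref{error} give
\begin{equation}\label{iii}
\cR'\le V+CQ^{1/2}\log T+Ct^{-3/2}\cR.
\end{equation}
Finally, $|V|\lesssim\int_0^{\rho^*}\osc(r)\,dr/r$. As $\xi$ is shallow, Lemma \ref{inner} yields
\begin{equation}\label{iv}
|V(t)|\le Ct^{12}\ \text{ on }[t_1,T],\qquad\cR(t_1)+t_1|V(t_1)|\le CZ.
\end{equation}

\emph{Step 3: the lower bound for the strain.} By \eqref{i} and \eqref{iii},
\[
(tV-\cR)'\ge\tfrac12tQ-Ct^{-1}\log^2T-Ct^{-6/5}\cR.
\]
Let $Y(t)=\int_{t_1}^ts^{-6/5}\cR\,ds$. Integrating and using \eqref{iv}, we obtain
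\begin{equation}\label{v}
\cR(t)+\frac12\int_{t_1}^tsQ\,ds\le tV(t)+CZ+CY(t).
\end{equation}
For $s\le t$, \eqref{i} and $Q\ge0$ give $sV(s)\le sV(t)+CY(t)$. So \eqref{v} at time $s$ implies $\cR(s)\le sV(t)_++CZ+CY(t)$. Therefore
\[
Y(t)\le Ct^{4/5}V(t)_++Ct_1^{-1/5}(Z+Y(t)).
\]
For large $T_2$ this gives $Y(t)\le Ct^{4/5}V(t)_++Z$. We return to \eqref{v} and find a constant $C_1\ge1$ such that
\begin{equation}\label{vi}
V(t)\ge-\frac{C_1Z}t,\qquad\cR(t)+\frac12\int_{t_1}^tsQ\,ds\le2tV(t)_++C_1Z.
\end{equation}
At time $T$, \eqref{split} now gives $S(x,x)\ge0.98A+V-CT^{-3/2}\cR\ge0.98A-1$. This is the first assertion.

\emph{Step 4: a particle with large vorticity cannot stay shallow.} Suppose that $|f(\xi)|\ge(4T)^{-9/10}$. If $tV\le C_1Z$ throughout $[t_1,T^{19/20}]$, then $\cR\le3C_1Z$ there, and \eqref{ii} gives
\[
\int_{t_1}^{T^{19/20}}sQ\,ds\gtrsim T^{19/10}\,T^{-9/5}Z^{-1}=T^{9/100}.
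\]
This contradicts \eqref{vi}. So there is $t_2\le T^{19/20}$ such that $V_2=V(t_2)$ satisfies $t_2V_2>C_1Z$.

Consider any time with $tV\ge C_1Z$. We write $o(1)$ for quantities that tend to zero uniformly as $T\to\infty$. By \eqref{vi} and \eqref{ii},
\[
\cR\le3tV,\qquad V\le(1+o(1))(Q\cR)^{1/2}.
\]
Hence $Q\gtrsim t^{-2}\cR$, and \eqref{i} gives $V'=(1+o(1))Q>0$. In particular $tV\ge C_1Z$ persists on $[t_2,T]$. Since $\cR\ge Z$, \eqref{iii} gives
\[
\cR'\le(1+o(1))(Q\cR)^{1/2}\le(1+o(1))\frac{Q\cR}V\le\Big(1+\frac1{400}\Big)\frac{V'\cR}V .
\]
Thus $\cR\le3t_2V(V/V_2)^{1/400}$, and
\[
\frac{V'}V\ge\frac V{2\cR}\ge\frac1{6t_2}\Big(\frac V{V_2}\Big)^{-1/400}.
\]
Integrating, we get $(V(T)/V_2)^{1/400}\gtrsim T/t_2\ge T^{1/20}$. Since $V_2\ge1/T$, it follows that $V(T)\gtrsim T^{19}$. This contradicts \eqref{iv}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{identity}]
We may take $x=0$. At infinity, $N^{(j)}(z)=O(|z|^{-1-j}\log|z|)$ and $F'=O(|z|^{-2})$. Cauchy's theorem gives $\int_\R NF'\,ds=0$. Since $g'=-\Im F'$ on the wall,
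\[
-\int_\R\Re N\,dg=\int_\R\Re N\,\Im F'\,ds=\frac12\Im\int_\R\overline NF'\,ds .
\]
Now $F=(zN)'$, so $F'=2N'+zN''$. Integration by parts gives
\[
\int_\R\overline NF'\,ds=\int_\R\overline NN'\,ds-\int_\R s|N'|^2\,ds .
\]
The last integral is real. By Green's formula, $\frac12\Im\int_\R\overline NN'\,ds=\iint_\Hp|N'|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dirichlet}]
Write $z=x+re^{i\alpha}$, and let $n(r)$ be the mean of $N(z)$ over $0<\alpha<\pi$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{n1}
|n(r_2)-n(r_1)|\le\big(Q\log(r_2/r_1)\big)^{1/2}\qquad\text{for }r_1<r_2.
\end{equation}
The mean value property gives $|N'(z)|\le Q^{1/2}/(r\sin\alpha)$. Since $|g|\le1$, we also have $|F'(z)|\lesssim1/\Im z$, and so $|N'(z)|=|F(z)-N(z)|/r\lesssim r^{-1}\log(2/\sin\alpha)$. We use the second bound where $\sin\alpha\le T^{-4}$, and the first elsewhere. Integration along the semicircle gives
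\begin{equation}\label{n2}
|N(x\pm r)-n(r)|\lesssim Q^{1/2}\log T+T^{-3}.
\end{equation}
For $r\le T^{-4}\rho_\delta$,
\[
|F(z)-F(x)|\le\frac1\pi\int_\R\frac{r\,|g(s)-g(x)|}{|z-s||x-s|}\,ds\lesssim\int_0^{\rho_\delta}\osc(s)\frac{ds}s+\delta\log\frac2{\sin\alpha}+\frac r{\rho_\delta}.
\]
So Lemma \ref{inner} gives $|n(T^{-4}\rho_\delta)-F(x)|\lesssim T^{-3}$. For $r\ge2\rho^*$, the formula
\[
N(z)=\frac1{\pi(z-x)}\int_\R g(s)\big(\log(z-s)-\log(x-s+i0)\big)\,ds
\]
shows that $|N(z)|\lesssim(\rho^*/r)\log(r/\rho^*)$. So $|n(T^4\rho^*)|\lesssim T^{-3}$. These two bounds, with \eqref{n1} and \eqref{n2}, prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{error}]
Put $\delta=t^{-4}$, $R=R_\delta$ and $r_+=e^{-At/4}$. If $t\le A^{1/10}$ (the \emph{early} case), let
\[
\theta=t^{-10},\qquad r_-=0,\qquad g_0=g.
\]
If $t>A^{1/10}$ (the \emph{late} case), let
\[
\theta=t^{-9/10},\qquad r_-=\exp(-t^{13}),\qquad g_0=\max(-\theta,\min(g,\theta)).
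\]
In the late case the total variation of $g_0$ satisfies
\begin{equation}\label{var}
\Var g_0=\int_{\{|f|\le\theta\}}|f'|\lesssim\theta^{3/4}.
\end{equation}
To see this, divide $I$ into $O(\theta^{-1/4})$ intervals of length at most $\theta^{1/4}$. On each of them a cubic Taylor polynomial $P$ satisfies $|f-P|\le\theta$ and $|f'-P'|\le\theta^{3/4}$. So each contributes at most $\int_{\{|P|\le2\theta\}}|P'|+\theta\lesssim\theta$.

\emph{Step 1: the tilt is $O(\theta)$.} Take a particle which at time $t$ has height in $[r_-,r_+]$ and horizontal distance at most $r_+$ from $X(I)$. Let $t'$ be the time at which its height was smaller by the factor $t^{-10}$. By \eqref{up}, $t-t'\le25A^{-1}\log t\le t/2$. By \eqref{tilt} and \eqref{cone},
\begin{equation}\label{fine}
|p(t)|\le t^{-10}+\frac2A\sup_{[t',t]}\frac{|u_1(z)-v(\Re z)|}{y}.
\end{equation}
By \eqref{L}, applied to its label, the particle stays within $Ct^{50}r_+$ of $X(0)$ on $[t',t]$. So, by (L3) and (L4), $b$ contributes at most $C/t+CA(t^{50}r_+)^{1/2}\lesssim1/t$ to the supremum. The field $K[\omega]$ contributes $O(a(z))$, by \eqref{a}. In the early case $A\ge t^{10}$, and therefore $|p(t)|\lesssim\theta$.

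In the late case, let $\tau\in[t',t]$ and $y(\tau)\le h\le1$. Then $h\ge t^{-10}r_-$. We apply Lemma \ref{thin} to each interval in \eqref{frozen}. It shows that the particles of height at most $h$ with feet in these intervals occupy an area $O(t^{-90}h^2)$. By \eqref{foot}, all other particles of height at most $h$ have $|\omega|\le2\theta+h$. Hence $a(z)\lesssim\theta+y\log(1/y)\lesssim\theta$, and again $|p(t)|\lesssim\theta$.

\emph{Step 2: averages of $W$.} For $c\in\R$ let $w(c,r)=r^{-2}\iint_{B(c,r)}|W|\lesssim1$. Put $\epsilon=\theta\Var g_0+t^{-10}$. We claim that
\begin{equation}\label{w1}
w(c,r)\lesssim\epsilon\qquad\text{for }t^{10}r_-\le r\le r_+.
\end{equation}
Indeed, $W=0$ at those points of $B(c,r)$ whose horizontal distance from $X(I)$ exceeds $r_+$. In the late case we discard the points of height below $r_-$, and the points whose foot or whose real part lies in one of the intervals \eqref{frozen} at time $t$. They have area $O(t^{-10}r^2)$. At any other point $\zeta$, Step 1 and \eqref{foot} bound $|W|$ by $r$ plus the variation of $g_0$ within distance $C\theta r$ of $\Re\zeta$. Integration gives \eqref{w1}.

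For large radii, put $r_1=L\exp(t^{1/20})\le r_+$. Lemma \ref{thin} with $J=I$, and the bound $\iint_{B(c,r)}|g|\le Lr$, give
\begin{equation}\label{w2}
\sup_{r\ge r_1}w(c,r)+\int_{r_1}^\infty w(c,r)\frac{dr}r\lesssim t^{-4}.
\end{equation}
For small radii, put $r_0=\frac14\min(\rho_\delta,L)$. By \eqref{osc} and Lemma \ref{inner},
\begin{equation}\label{w3}
\sup_{B(x,2r_0)}|W|+\int_0^{r_0}w(x,r)\frac{dr}r\lesssim t^{-3}.
\end{equation}
We have $r_0\ge\frac18Le^{-R}$, so $\log(r_1/r_0)\lesssim R+t^{1/20}$. In the late case, \eqref{L} and shallowness also give
\begin{equation}\label{r0}
r_0\ge\exp(-2t^{12})\ge t^{20}r_-.
\end{equation}

\emph{Step 3: the bound for $E$.} Let $\ell=|x-x'|>0$. We split the integral in \eqref{split} into $B(x',\ell/2)$ and its complement, and obtain
\[
|E(x')|\lesssim\int_0^\infty w(x,r)\frac{dr}r+\frac1\ell\int_0^\ell w(x',r)\,dr .
\]
The second term is $O(\epsilon+t^{-3})$. This follows from \eqref{w3} if $\ell\le r_0$, and from \eqref{w1}, \eqref{w2} and \eqref{r0} otherwise. Therefore
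\[
\sup|E|\lesssim\epsilon\,(R+t^{1/20})+t^{-3}.
\]
In the early case the right side is $O(t^{-3}(1+R))$ and $\Var g\le4$, so the lemma follows. In the late case $\epsilon\lesssim\theta^{7/4}=t^{-63/40}$. With \eqref{var}, we get
\[
\sup|E|\lesssim t^{-61/40}(1+R),\qquad\Big|\int E\,dg_0\Big|\lesssim t^{-11/5}(1+R).
\]

\emph{Step 4: the collapsed part.} It remains to bound $\int E\,d(g-g_0)$ in the late case. The function $g-g_0$ has variation at most $4$ and vanishes outside the union of the intervals \eqref{frozen}. Each component of this union has length at most $14t^4\exp(-t^{20})$. The components that come within $\rho_\delta/2$ of $x$ lie within $\rho_\delta$ of $x$. Together they contribute at most $2\delta\sup|E|$.

On each remaining component $d(g-g_0)$ has integral zero, so only the oscillation of $E$ matters. The function $(x'-x)E(x')$ is a combination of the wall velocity of $\omega1_\Sigma$ and a primitive of $Hg\in L^2$. Its $\dot C^{1/2}$ norm is therefore bounded. By \eqref{r0}, the oscillation of $E$ on such a component is $O(t^{-4}(1+R))$. This completes the proof.
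\end{proof}

\section{The half plane and the flow past an obstacle}

We now construct a local flow from a solution of \eqref{euler}--\eqref{BSL}. In this section constants depend on $D$ and $\mathcal C$, but not on $A$ or $\omega_0$. After rescaling time and vorticity, we may assume that $\norm{\omega_0}_{C^4}\le1$ and that $A=1/\varepsilon$ is large.

Write $u^*=\nabla\varphi$. In setting (H), $\varphi=(x_2^2-x_1^2)/2$, and the rear point is the origin. In setting (E), let $\mathcal T$ be the conformal map of $D$ onto the exterior of the unit disk with $\mathcal T(\infty)=\infty$ and $\mathcal T'(\infty)>0$. It is smooth up to the boundary and bi-Lipschitz, and
\[
\varphi=\Re(\mathcal T+1/\mathcal T-2)/\mathcal T'(\infty).
\]
The rear point is $\mathcal T^{-1}(1)$, and $\Gamma=\mathcal T^{-1}((-\infty,-1])$. In both settings $\varphi\le0$ on $\partial D$, with equality only at the rear point, and $|\nabla\varphi|$ is bounded below away from the stagnation points. The method of images gives
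\begin{equation}\label{kernel}
|K_D[\omega](z)|\le C\iint_D\frac{|\omega(\zeta)|}{|z-\zeta|}\le C.
\end{equation}

\begin{proof}[Proof of Theorems \ref{main} and \ref{collapse}]
\emph{Step 1: coordinates.} Near the rear point we use the coordinate $x+iy=iM(\mathcal T-1)/(\mathcal T+1)$ in setting (E), with $M$ large. In setting (H) we keep the given coordinates. Let $\mathcal S$ be the inverse coordinate map, and $\Pi=[-10,10]\times[0,2]$. In $\Pi$ the particles move with velocity
\[
\kappa\nabla^\perp(A\Psi^*+\Psi),\qquad\kappa=|\mathcal S'(0)/\mathcal S'|^2,\qquad\Delta\Psi^*=0,\qquad-\Delta\Psi=\omega/\kappa,
\]
where $\Psi^*$ and $\Psi$ vanish on the wall. There is $\nu>0$ such that, as $M\to\infty$,
\[
\kappa\to1,\qquad\Psi^*\to-\nu xy,\qquad|\mathcal S'(0)|^{-2}\varphi\to\nu(y^2-x^2)/2
\]
smoothly on $\Pi$. In setting (H) these are equalities, with $\nu=1$. Fix $M$ large. Then fix $\eta>0$ so small that the set $U=\{\varphi>-\eta\}$ stays away from the front point, meets $\partial D$ only in $\Pi$, and meets $\Pi\cap\{y\le3/2\}$ only where $|x|<2$.

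\emph{Step 2: the vorticity enters $U$.} Along trajectories, \eqref{kernel} gives
\begin{equation}\label{lyap}
\frac{d\varphi}{dt}\ge A|\nabla\varphi|^2-C|\nabla\varphi|.
\end{equation}
So $U$ is forward invariant for large $A$. A trajectory of $\nabla\varphi$ that never enters $U$ must converge to the front point, and hence lies in $\Gamma$. By compactness, the flow of $\nabla\varphi$ maps $\mathcal C$ into $U$ at some time $s_0$. On the time interval $[0,s_0/A]$, the trajectories of $u$ and of $Au^*$ differ by $O(1/A)$. Thus $\omega$ is supported in $U$ from time $s_0/A$ on.

On that interval the support stays in a fixed compact set, so Schauder estimates give $\norm{K_D[\omega]}_{C^4}\le C\norm\omega_{C^4}$. The growth rate of $\norm\omega_{C^4}$ is then at most $C(A+\norm\omega_{C^4})$, and this norm stays bounded for large $A$. We take $s_0/A$ as the new initial time.

\emph{Step 3: the local flow.} Let $\chi(y)$ be a cutoff equal to $1$ for $y\le5/4$ and to $0$ for $y\ge3/2$. Let $\widetilde\omega=\chi\omega$ on $\Pi$, extended by zero. It is smooth and supported in $I\times[0,2]$. After rescaling time and vorticity by a fixed constant, $\norm{\widetilde\omega(\cdot,0)}_{C^4}\le1$.

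Let $G$ be the inverse of the Dirichlet operator $-\Delta$ in $\Hp$. The function $h=\Psi-G[\widetilde\omega/\kappa]$ is bounded on $\Pi$, harmonic for $y<5/4$, and zero on the wall. So its derivatives are bounded on $[-9,9]\times[0,1]$. Let $\chi_1(x)$ be a cutoff equal to $1$ for $|x|\le5$ and to $0$ for $|x|\ge9$. In $\Sigma$ we define
\begin{gather*}
\widetilde\kappa=1+\chi_1(\kappa-1),\qquad\widetilde\Psi^*=-\nu xy+\chi_1(\Psi^*+\nu xy),\\
\widetilde u=\widetilde\kappa\,\nabla^\perp\big(A\widetilde\Psi^*+G[\widetilde\omega/\widetilde\kappa]+\chi_1h\big).
\end{gather*}
This field is the true velocity where $|x|\le5$. So $(\widetilde\omega,\widetilde u)$ satisfies (L1) and (L2). Next,
\[
b=\widetilde u-K[\widetilde\omega]=A\widetilde\kappa\nabla^\perp\widetilde\Psi^*+\widetilde\kappa\nabla^\perp(\chi_1h)+\big(\widetilde\kappa K[\widetilde\omega/\widetilde\kappa]-K[\widetilde\omega]\big).
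\]
The kernel of the last term contains the factor $\widetilde\kappa(z)-\widetilde\kappa(\zeta)$. Its derivatives of order $j\le2$ in $z$ are $O(|z-\zeta|^{-j})$. So this term is bounded in $C^{1,1/2}$, and so is the second term. For large $M$ and $A$, (L3) follows with $\nu A$ in place of $A$.

\emph{Step 4: condition \textup{(L4)}.} On the wall $\partial_yK_1[\widetilde\omega]=-\widetilde\omega$. For $|x|\le5$ we also have $\partial_y\widetilde u_1=v\,\partial_y\kappa/\kappa-\omega$ there. So $\partial_yb_1=v\,\partial_y\kappa/\kappa$, which is zero in setting (H). The particle $X(0,t)$ stays in $U$. In setting (E) it thus suffices to show that $|v(X(0,t),t)|\le C/t$ for $1\le t\le T$, assuming \eqref{boot}.

By \eqref{up}, the flow crosses the top of the box $[-3,3]\times[0,1]$ upward. The sides of the box lie outside $U$. So no particle with nonzero vorticity enters the box. Let $1/2\le t\le T$. By \eqref{up}, those of these particles that are still in the box at time $t/2$ have area at most $Ce^{-cAt}$. All the others satisfy $\varphi\ge cAt$ at time $t$, by \eqref{lyap}, and so their distance from $\partial D$ is at least $cAt$. Now \eqref{kernel} gives $|K_D[\omega]|\le C/t$ on $\partial D$. Hence $X=X(0,t)$ satisfies
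\[
X'=Av^*(X)+O(1/t),\qquad v^*=\kappa\,\partial_y\Psi^*,
\]
where $v^*(0)=0$ and $-2\nu\le(v^*)'\le-\nu/2$. It follows that $A|X|\le C/t$ for $1\le t\le T$, and then that $|X'|\le C/t$. This proves (L4), with $C_0$ independent of $A$.

\emph{Step 5: conclusion.} For small $\varepsilon$, Theorem \ref{localthm} applies. The trace of $\omega$ is supported in $\partial D\cap U$, where it equals the trace of $\widetilde\omega$. This proves Theorem \ref{collapse}.

If $\lambda=\frac12\max_{\partial D}|\omega_0|>0$, then $|\omega|$ falls from $2\lambda$ to $\lambda$ along an arc of length at most $n\exp(-e^{ct})$. This gives Theorem \ref{main}(i), with a smaller $c$. If $\omega_0=0$ on $\partial D$, then on the wall $\partial_x\omega=0$ and
\[
(\partial_t+v\partial_x)\partial_y\omega=-\partial_y\widetilde u_2\,\partial_y\omega .
\]
By \eqref{up}, $\partial_y\widetilde u_2\ge2\nu A/5$ there. This proves Theorem \ref{main}(ii).
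\end{proof}

\end{document}
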